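\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}_\Lambda}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Blowup Rates for Cohomogeneity-One\\ Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Madnick and Wood identified the blowup models of almost-calibrated cohomogeneity-one Lagrangian mean curvature flow in the zero level set of the moment map on $\C^n$. In the same setting, and for every $n\ge2$, we determine the speed of every finite-time singularity. Each singularity has an integer order $K\ge1$, which fixes the asymptotics of the curvature up to a constant factor. For $K=1$ the rate is faster than Type I by less than any power, and its constant is universal and explicit.

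We show that every order occurs for every blowup model, that order one is stable and generic, and that the mean curvature stays bounded exactly when $K\ge2$.
\end{abstract}

\tableofcontents

\section{Introduction}

Thomas and Yau \cite{TY} and Joyce \cite{J} proposed using mean curvature flow to break a Lagrangian submanifold of a Calabi--Yau manifold into special Lagrangian pieces. The breaking is expected to happen at neck pinches, where a small copy of an asymptotically conical special Lagrangian shrinks to a point. To describe such a singularity one needs both the shape of the neck and the speed at which it closes.

The shape is understood in the presence of enough symmetry. Let $G\le\SU(n)$ be compact and connected, with moment map $\mu$. Let $L_t\subset\mu^{-1}(0)$ be a Lagrangian mean curvature flow (LMCF) of \emph{cohomogeneity one}, meaning that $L_t$ is a union of $(n-1)$-dimensional $G$-orbits of a single type. Then $L_t$ is generated by a profile curve $\gamma_t\subset\C\setminus\{0\}$ which solves
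\begin{equation}\label{eq-curve}
(\partial_t\gamma)^\perp=\vec k-(n-1)\frac{\gamma^\perp}{|\gamma|^2}.
\end{equation}
Building on work of Neves \cite{N} and Wood \cite{W} for $G=\SO(n)$, Madnick and Wood \cite[Thm.\ 1.2]{MW} proved that an almost-calibrated flow of this kind can only become singular at the origin. Its Type I blowup is a pair of special Lagrangian cones, and its Type II blowup is a smooth special Lagrangian asymptotic to them. They also showed that each such model occurs \cite[Thm.\ 1.3]{MW}. These results give no rate.

Stolarski and Su \cite{SS1,SS2} recently constructed particular cohomogeneity-one flows whose curvature is comparable to $(T-t)^{-K/2}$, for $K\ge2$ when $n\ge4$ and for $K=2,3,4$ when $n=3$. They showed that their examples with $K\ge3$ have bounded mean curvature \cite{SS3}. For surfaces, and without symmetry, neck pinches were analysed by Lotay, Schulze and Sz\'ekelyhidi \cite{LSS}. Sz\'ekelyhidi \cite{Sz} introduced nondegenerate neck pinches, proved that they are stable, and showed that any neck pinch can be perturbed to one near the singular time. Lotay and Oliveira \cite{LO2} proved that the mean curvature is unbounded at a nondegenerate neck pinch. These works do not determine the rate of an arbitrary singularity, or the exact rate of a stable one. We do both in the setting of \cite{MW}.

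\subsection*{Overview of Results}

Write $a(t):=\operatorname{dist}(0,L_t)$ for the size of the neck. Our main theorem is proved in Sections \ref{sec-area} and \ref{sec-neck}.

\begin{theorem}[Classification of Blowup Rates]\label{thm-rates}
Let $n\ge2$, and let $L_t\subset\mu^{-1}(0)$, $t\in[0,T)$, be a connected almost-calibrated cohomogeneity-one LMCF with a singularity at time $T<\infty$. As $t\to T$, the submanifolds $a(t)^{-1}L_t$ converge locally smoothly to a special Lagrangian $L^\infty$, and $a(t)\sup_{L_t}|A|\to\sup_{L^\infty}|A|$.

Moreover, there is an integer $K\ge1$, the \emph{order} of the singularity, such that with $s=T-t$ and $\tau=-\log s$,
\[
a(t)\sim\begin{cases}
c_n\,\sqrt s\;\tau^{-1/(n-2)} & \text{if } n\ge3,\ K=1,\\[2pt]
c\,s^{K/2} & \text{if } n\ge3,\ K\ge2,\\[2pt]
2\sqrt2\,e^{-(1+\gamma_E)/2}\,\sqrt s\;e^{-\sqrt{\tau/2}} & \text{if } n=2,\ K=1,\\[2pt]
c\,s^{K/2}\,\tau^{-K/(2K-2)} & \text{if } n=2,\ K\ge2.
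\end{cases}
\]
Here $c>0$ depends on the flow, $\gamma_E$ is Euler's constant, and
\[
c_n^{\,n-2}=2^{n-1}\,\Gamma\!\left(\tfrac n2-1\right)\beta_n,\qquad \beta_n:=\int_1^\infty\frac{r\,dr}{\sqrt{r^{2n}-1}}.
\]
\end{theorem}

The order also decides whether the velocity of the flow blows up. This includes the borderline case $K=2$, in which, for $n\ge3$, the neck closes linearly in time.

\begin{theorem}[Boundedness of the Mean Curvature]\label{thm-H}
In Theorem \ref{thm-rates}, $\sup_{L_t}|\vec H|$ stays bounded as $t\to T$ if and only if $K\ge2$.
\end{theorem}

In Section \ref{sec-exist} we show that nothing can be removed from the list of rates.

\begin{theorem}[Existence of Singularities with Prescribed Rates]\label{thm-exist}
Let $n\ge2$ and $K\ge1$. Let $L^\infty\subset\mu^{-1}(0)$ be a connected cohomogeneity-one special Lagrangian at distance $1$ from the origin. Then there is a flow as in Theorem \ref{thm-rates} with model $L^\infty$ and order $K$. The oscillation of its Lagrangian angle may be taken arbitrarily small.
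\end{theorem}

For an almost-calibrated flow, the curve $\gamma_t^n$ is a Lipschitz graph (see \S\ref{sec-graph}). Up to rotation, initial conditions therefore belong to one of the spaces
\[
\cX:=\{u_0\colon\R\to\R\ :\ \operatorname{Lip}(u_0)\le\Lambda,\ u_0(0)>0\},
\]
to which we give the topology of locally uniform convergence. In Section \ref{sec-generic} we prove that the universal rates are the typical ones.

\begin{theorem}[Generic Singularities]\label{thm-generic}
The initial conditions which form a singularity of order one are an open subset of $\cX$, and are dense among those which form a finite-time singularity. In fact, for each $u_0\in\cX$ and almost every $\lambda>-u_0(0)$, the flow from $u_0+\lambda$ either exists for all time or forms a singularity of order one.
\end{theorem}

The proofs rest on one function $f(r,t)$, which measures the area that the profile curve cuts out of the disc of radius $r$. Outside the neck, $f$ solves a linear equation close to the radial heat equation on $\R^n$. Inside the neck it is positive and increasing, and this takes the place of a boundary condition. We show that $f$ vanishes to finite order at the singular point, so that it blows up to a caloric polynomial of some degree $2K$. We then relate the coefficient of that polynomial to $a(t)$ and derive an ODE for it.

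The function $f$ behaves like the time integral of the temperature around a melting ball of ice. Apart from the constants, our rates are those found for the radial Stefan problem in \cite{HV,HR,Z}, whose singularities were recently classified by Kriventsov and Weiss \cite{KW}. We use no results about that problem. Zero counting has been used to classify Type II rates for semilinear heat equations, for instance by Mizoguchi \cite{Mi}.

\medskip
\noindent\textbf{Conventions:}
\begin{enumerate}
\item Lagrangians are properly immersed and have no boundary. A flow is almost-calibrated if its Lagrangian angle takes values in a fixed interval of length less than $\pi$. We impose no other condition at infinity.
\item We write $X\sim Y$ if $X/Y\to1$, and $X\asymp Y$ if $X/Y$ lies between two positive constants. The constants $c,C>0$ may change from line to line.
\end{enumerate}

\section{Preliminaries}

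In this section we rewrite the flow as a scalar equation and collect its basic properties.

\subsection{Reduction to a Graph}\label{sec-graph}

We use the following facts from \cite[\S4.4]{MW}. A connected cohomogeneity-one Lagrangian in $\mu^{-1}(0)$ is the $G$-orbit of a connected curve $\gamma$ in a punctured complex line, and every curve in that line generates such a Lagrangian. With a suitable identification of the line with $\C$, the Lagrangian angle is $\theta=\arg\gamma'+(n-1)\arg\gamma$ modulo $\pi$, and $|A|^2\le|\vec k|^2+C|\gamma|^{-2}$. Mean curvature flow is equivalent to (\ref{eq-curve}), whose normal speed is the arclength derivative of $\theta$.

Put $w=\gamma^n$ and $r=|w|^{1/n}$; reductions of this kind appear in \cite{TY,LO1}. Then $\theta=\arg w'$. After a rotation, an almost-calibrated flow thus becomes a family of entire graphs
\[
\Gamma_t=\{w=x+iu(x,t)\},\qquad |u_x|\le\Lambda,\qquad u(0,t)>0 .
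\]
The map $z\mapsto z^n$ is conformal with factor $nr^{n-1}$, so (\ref{eq-curve}) becomes
\begin{equation}\label{eq-u}
u_t=n^2|w|^{2-2/n}\,\theta_x,\qquad \theta=\arctan u_x .
\end{equation}
Special Lagrangians correspond to straight lines, and $a(t)^n=\operatorname{dist}(0,\Gamma_t)\asymp u(0,t)$.

In the $w$-plane we always measure area with the density $n^{-2}|w|^{2/n-2}$, which comes from the plane of $\gamma$. Equation (\ref{eq-u}) is then an \emph{area law}, of the kind used in \cite{N}: over an interval $[x_1,x_2]$, the graph sweeps out signed area at the rate $\theta(x_2,t)-\theta(x_1,t)$.

\subsection{Curvature Estimates and Well-Posedness}

\begin{lemma}[Interior Estimates]\label{lem-est}
Let $u$ solve (\ref{eq-u}) in $\cX$ for $t\in[0,T)$. With $w=x+iu(x,t)$ and $d=|u(x,t)-u(x,t')|$, we have
\begin{align}
d^2\,(|w|+d)^{2/n-2}&\le C|t-t'|,\label{eq-holder}\\
|\partial_x^j\partial_t^lu(x,t)|&\le C\,r^{(n-1)(1-j)}\min\{r,\sqrt t\}^{1-j-2l}\qquad(j+l\ge1),\label{eq-deriv}
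\end{align}
where $C$ depends only on $n,\Lambda,j,l$.
\end{lemma}

\begin{proof}
Over an interval of length $cd$ about $x$, the two graphs are at least $d/2$ apart, and the region between them lies in the disc of radius $|w|+Cd$. By the area law this region has area at most $\pi|t-t'|$, which gives (\ref{eq-holder}).

For (\ref{eq-deriv}), scale so that $r=1$. By (\ref{eq-holder}) we have $\frac12\le|w|\le2$ on a backward parabolic cylinder of radius $c\min\{1,\sqrt t\}$. There (\ref{eq-u}) is uniformly parabolic and $u_x$ is bounded, so the standard interior estimates \cite{LSU} apply.
\end{proof}

In particular, if $T<\infty$ then $u$ extends continuously to $t=T$, and smoothly where $w\ne0$. A singularity at time $T$ requires $u(0,T)=0$.

\begin{lemma}[Well-Posedness]\label{lem-wp}
\emph{(a)} Each $u_0\in\cX$ generates a unique maximal solution of (\ref{eq-u}) in $\cX$, continuous for $t\in[0,T)$ and smooth for $t>0$. If $T<\infty$, then $u(0,T)=0$.

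\emph{(b)} If $u_0\ge\tilde u_0+\lambda$ with $\lambda\ge0$, then $u\ge\tilde u+\lambda e^{-C\sqrt t}$ on any common interval of existence $[0,t_1]$. Here $C$ depends only on $n,\Lambda,t_1$ and positive upper and lower bounds for $u(0,\cdot)$ and $\tilde u(0,\cdot)$.

\emph{(c)} If $u_0^i\to u_0$ in $\cX$, then $\liminf T_i\ge T$, and $u^i\to u$ locally smoothly on $\R\times(0,T)$. This holds up to $t=0$ if the initial conditions converge locally smoothly.
\end{lemma}

\begin{proof}
By (\ref{eq-deriv}), the difference $U=u-\tilde u$ solves $U_t=A_2U_{xx}+A_1U_x+A_0U$, where
\[
0<A_2\le C(1+x^2),\qquad |A_1|\le Ct^{-1/2}(1+|x|),\qquad |A_0|\le Ct^{-1/2}.
\]
As $U$ grows at most linearly, the maximum principle with the barrier $e^{C\sqrt t}(1+x^2)$ gives (b), and hence uniqueness.

If $u_0$ is smooth and linear near $\pm\infty$, its profile curve has bounded geometry, and short-time existence is standard. The maximum principle for $\theta$ preserves the Lipschitz bound, and Lemma \ref{lem-est} continues the solution for as long as $u(0,t)$ stays away from zero. Existence for general $u_0$, and part (c), follow from Lemma \ref{lem-est}, the Arzel\`a--Ascoli theorem and uniqueness.
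\end{proof}

\subsection{Convergence of the Lagrangian Angle}

The next proposition is essentially the blowup analysis of \cite{N,W,MW}. We include a short proof of the form we need.

\begin{proposition}\label{prop-angle}
Suppose that $T<\infty$ and $u(0,T)=0$. Then there is a constant $\overline\theta$ such that $\theta\to\overline\theta$ and $|w|u_{xx}\to0$ as $(x,t)\to(0,T)$. Moreover $\frac{d}{dt}a^2\to0$ as $t\to T$.
\end{proposition}

\begin{proof}
Let $\Sigma_t$ be the $\SO(n)$-invariant flow with the same profile curve. Its volume in $B_r$ is a constant multiple of the length of $\Gamma_t\cap\{|w|<r^n\}$, so is at most $Cr^n$. The angle $\theta$ solves the heat equation on $\Sigma_t$. By the weighted form of Huisken's monotonicity formula \cite{EH}, the integrals of $1$, $\theta+\pi$ and $\theta^2$ against the backward heat kernel $\Phi$ centred at $(0,T)$ are nonincreasing, and
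\[
\int_{T/2}^T\int_{\Sigma_t}\Big(|\nabla\theta|^2+\Big|\vec H+\frac{X^\perp}{2(T-t)}\Big|^2\Big)\Phi<\infty .
\]
By Lemma \ref{lem-est}, the rescalings $\rho^{-n}u(\rho^nx,T+\rho^2t)$ subconverge locally uniformly as $\rho\to0$, and smoothly for $x\ne0$. Any limit has $\vec H=X^\perp=0$ for $x\neq0$, so it is a static pair of half-lines from the origin. By the area law over $[-1,1]$, they have the same angle $\overline\theta$. This angle is the limit of $\int\theta\Phi/\int\Phi$, so it does not depend on the subsequence.

Let $X_i\in\Sigma_{t_i}$ with $(X_i,t_i)\to(0,T)$, and put $\rho_i^2=|X_i|^2+T-t_i$. The monotonicity formula centred at $(X_i,t_i)$ bounds $(\theta-\overline\theta)^2(X_i,t_i)$ by a Gaussian integral of $(\theta-\overline\theta)^2$ at time $T-2\rho_i^2$. This tends to zero by the previous paragraph and the volume bound. Hence $\theta\to\overline\theta$.

Interpolation with (\ref{eq-deriv}) now gives $|w|u_{xx}\to0$, that is, $r|\vec H|\to0$. Finally, $|a'(t)|$ is at most the value of $|\vec H|$ at the point nearest the origin.
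\end{proof}

It follows that $a^{-n}\Gamma_t$ converges locally smoothly to a line at distance $1$ from the origin. Since $|A|\le C(1+r^{-1})$ for $t\ge T/2$, this proves the first paragraph of Theorem \ref{thm-rates}.

\section{The Area Function and the Order of a Singularity}\label{sec-area}

We now introduce the function $f$ and show that it blows up to a caloric polynomial (Theorem \ref{thm-order}). The main difficulty is to exclude vanishing to infinite order, which we do by counting zeros.

\subsection{The Area Function}

The disc $D_r=\{|w|<r^n\}$ has area $\pi r^2/n$. Define
\[
f(r,t):=\tfrac12\Area(D_r)-\Area\big(D_r\cap\{\operatorname{Im}w>u(\operatorname{Re}w,t)\}\big).
\]
Then $|f|\le\frac{\pi}{2n}r^2$, and $f=\frac\pi{2n}r^2$ for $r\le a$. For a line at distance $a^n$ from the origin, $f=a^2\bar f(r/a)$, where $\bar f(0)=0$ and $\bar f'(\rho)=\frac{2\rho}n\arcsin\min\{1,\rho^{-n}\}$. Integration by parts gives, as $\rho\to\infty$,
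\begin{equation}\label{eq-fbar}
\bar f(\rho)=\frac{\rho^2}n\arcsin\rho^{-n}+\int_1^\rho\frac{r\,dr}{\sqrt{r^{2n}-1}}
=\begin{cases}\beta_n+o(1),&n\ge3,\\ \log\rho+c_0+o(1),&n=2,\end{cases}
\end{equation}
where $c_0=\frac12(1+\log2)$.

Let $\omega(r,t)$ be the oscillation of $\theta(\cdot,t)$ over $|x|\le r^n$, and write $D=r\partial_r$.

\begin{lemma}[Structure of the Area Function]\label{lem-f}
There is $\omega_0(n)>0$ such that the following hold wherever $\omega=\omega(r,t)<\omega_0$, with constants depending only on $n$.

\emph{(a)} We have $f=a^2\bar f(r/a)+O(\omega r^2)$, and $f_r=a\bar f'(r/a)+O(\omega r)$ almost everywhere. In particular, $f_r\ge cr$ for $r\le3a$.

\emph{(b)} For $r\ge2a$, the curve $\Gamma_t$ crosses $\partial D_r$ transversally at exactly two points $\pm r^ne^{in\phi_\pm}$, where $+$ labels the point of exit. The angles $\theta_\pm$ at these points and the functions $p_\pm:=D\phi_\pm$ satisfy
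\begin{gather}
\theta_\pm=n\phi_\pm+\arctan p_\pm,\qquad r\,\partial_t\phi_\pm=\partial_r\theta_\pm,\label{eq-branch}\\
\arctan p_\pm=\mp\arcsin\big((a/r)^n\big)+O(\omega).\label{eq-p}
\end{gather}

\emph{(c)} For $r\ge2a$ we have $f_r=r(\phi_+-\phi_-)$, $f_t=\theta_+-\theta_-$, and
\begin{equation}\label{eq-f}
\cP f:=f_t-bf_{rr}-\frac{n-b}r f_r=0 ,
\end{equation}
where $b$ is a smooth function of $(p_+,p_-)$ with $\frac34\le b\le1$ and $1-b\le\max p_\pm^2$.
\end{lemma}

\begin{proof}
We may assume $r>a$. Take the tangent line at a point nearest the origin, and let $\theta_0$ be its angle. The part of $\Gamma_t$ over $|x|\le r^n$ lies between the two lines through that point with angles $\theta_0\pm\omega$. These are at distance $a^n\cos\omega$ from the origin, and $|\arcsin(q\cos\omega)-\arcsin q|\le\omega$ for $q\in[0,1]$. So every intersection of $\Gamma_t$ with $\partial D_r$ is within an angle $O(\omega)$ of an intersection of the tangent line with $\partial D_r$. This gives (a). For $r\ge2a$ it shows that all crossings on one side are transverse and in the same direction, so that there is only one. It also gives $n\phi_\pm=\theta_0\pm\arcsin((a/r)^n)+O(\omega)$.

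The first identity in (\ref{eq-branch}) comes from differentiating $r^ne^{in\phi_\pm}$, and (\ref{eq-p}) follows. The second identity and the formula for $f_t$ are the area law, while the formula for $f_r$ is immediate from the definition. Finally, $p_+-p_-=f_{rr}-f_r/r$. Hence (\ref{eq-f}) holds with $b$ the mean of $(1+p^2)^{-1}$ between $p_-$ and $p_+$.
\end{proof}

We will often use the identities
\begin{equation}\label{eq-powers}
\cP(r^k)=-k(bk+n-2b)\,r^{k-2},\qquad \cP(r^2+2nt)=0 .
\end{equation}

\emph{Until the end of Section \ref{sec-neck}, we fix a singular flow and translate time so that $T=0$.} We write
\[
s=-t,\qquad \varrho=\max\{r,\sqrt s\},\qquad Q_\rho=[0,\rho]\times[-\rho^2,0],\qquad m(\rho)=\sup_{Q_\rho}|f| .
\]
We work in $Q_{r_0}$ for a small $r_0>0$. By Proposition \ref{prop-angle}, $|w|^2$ is strictly convex in $x$ near the singular point. So the two branches exist for all $r\in(a,r_0]$, and for $t<0$ the function $f$ is $C^1$ with $|f_t|\le\omega$. The same proposition gives
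\[
a^2=o(s),\qquad m(\rho)=o(\rho^2),\qquad b\to1\ \text{ as }\ \varrho+a/r\to0 .
\]
If $r\ge8a(t)$, the cylinder $[r/2,2r]\times[t-r^2,t]$ lies in the region where (\ref{eq-f}) holds, and by Lemma \ref{lem-est} the coefficient $b$ has scale-invariant derivative bounds there. Schauder estimates therefore give
\begin{equation}\label{eq-schauder}
|f_t|+|f_{rr}|+|f_r|/r\le C\,m(2\varrho)/r^2\qquad(r\ge8a).
\end{equation}

\subsection{Counting Zeros}

We use two classical facts. First, smooth solutions of (\ref{eq-u}) are real analytic in $x$ wherever $w\ne0$, up to and including the final time \cite{F}. Second, Sturm's theorem \cite{A}: suppose that a function solves a linear parabolic equation with smooth coefficients on a rectangle and has no zeros on the lateral sides. Then its number of zeros is finite after the initial time, is nonincreasing, and drops across any time at which there is a multiple zero.

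To apply Sturm's theorem up to the singular time we need backward uniqueness on a half-line. The proof below uses a Carleman inequality in the manner of \cite{ESS}.

\begin{lemma}[Backward Uniqueness]\label{lem-bu}
Let $v_t=A_2v_{\xi\xi}+A_1v_\xi+A_0v$ on $[1,\infty)\times[-\delta,0]$, where $A_2\ge c>0$ and the $A_j$ are bounded together with all their derivatives. Suppose that $v$ is smooth, that $v$ and its derivatives grow at most polynomially, and that $v(\cdot,0)=0$. Then $v(\cdot,t)$ vanishes on a half-line for some $t<0$.
\end{lemma}

\begin{proof}
Put $y=\int_1^\xi A_2^{-1/2}d\xi$, $B=A_2y_{\xi\xi}+A_1y_\xi-y_t$ and $\Psi=\frac12\int_1^\xi By_\xi\,d\xi$. In the coordinates $(y,t)$, the function $V=e^\Psi v$ solves $V_t=V_{yy}+qV$, where
\[
q=A_0+\Psi_t-\tfrac12y_tB-\tfrac12B_y-\tfrac14B^2
\]
and the time derivatives in this formula are taken at fixed $\xi$. The functions $B_\xi$ and $y_{t\xi}$ are bounded with all their derivatives. It follows that, in the coordinates $(y,t)$,
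\[
|q_t|\le\eta(1+y^2),\qquad |q_y|\le\eta(1+y)
\]
for some constant $\eta$, and that $V$ and its derivatives are $O(e^{\eta y^2})$. After a parabolic rescaling, this holds for $t\in[-1,0]$ with $\eta$ as small as we wish.

The Appell transform $\hat V(y,t)=t^{-1/2}e^{-y^2/4t}\,V(\frac yt,\frac12-\frac1t)$, for $t\in[1,2]$, solves an equation of the same form. Its potential $\hat q$ obeys the same bounds with $C\eta$ in place of $\eta$. Moreover $\hat V(\cdot,2)=0$, and $\hat V$ and its derivatives are $O(e^{-y^2/9})$.

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $\lambda>0$ put
\[
\Phi=\lambda(t-1)y+y^2/10,\qquad W=e^\Phi\,\chi\big((t-1)y\big)\,\hat V .
\]
Then $W$ vanishes at $t=1$, at $t=2$ and for $y\le1$, and it decays rapidly in $y$. We have $e^\Phi(\partial_t-\partial_y^2-\hat q)e^{-\Phi}=\mathcal A-\mathcal S$, where
\[
\mathcal A=\partial_t+2\Phi_y\partial_y+\Phi_{yy},\qquad \mathcal S=\partial_y^2+\Phi_y^2+\Phi_t+\hat q .
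\]
Integrating by parts,
\[
\|(\mathcal A-\mathcal S)W\|^2\ge-2\langle\mathcal AW,\mathcal SW\rangle
=\iint\tfrac45W_y^2+\big(4\lambda\Phi_y+\tfrac45\Phi_y^2+\hat q_t+2\Phi_y\hat q_y\big)W^2 .
\]
On the support of $W$ we have $\Phi_y\ge y/5\ge1/5$. So for small $\eta$ the right side is at least $\frac1{50}\|W\|^2$. The function $(\mathcal A-\mathcal S)W$ is supported where $1\le(t-1)y\le2$, so the left side is at most $Ce^{4\lambda}$. Letting $\lambda\to\infty$ shows that $\hat V=0$ where $(t-1)y>2$.
\end{proof}

\begin{proposition}\label{prop-zeros}
There are arbitrarily small $r$ with $f(r,0)\ne0$. The number of zeros of $f(\cdot,t)$ in $(0,r_0]$ is bounded as $t\to0$.
\end{proposition}

\begin{proof}
The curve $-\Gamma_t$ is the graph of $-u(-x,t)$, which also solves (\ref{eq-u}). Hence the even function $v(x,t)=u(x,t)+u(-x,t)$ solves a linear parabolic equation, with smooth coefficients for $t<0$. Its zeros are the antipodal pairs of points on $\Gamma_t$. Note that $f_r(r,t)=0$ exactly when the two points of $\Gamma_t\cap\partial D_r$ are antipodal.

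For $x\ge1$ put $\xi=x^{1/n}$. The right side of (\ref{eq-u}) is $x^{2-2/n}u_{xx}$ times a smooth positive function of $(u/x,u_x)$. By (\ref{eq-deriv}), $u/x$ and $u_x$ are bounded with all their $(\xi,t)$-derivatives for $t$ near $0$. So the equation for $v$ has the form required in Lemma \ref{lem-bu}.

Suppose that $v(\cdot,0)$ vanishes on an interval. By analyticity it vanishes for all $x>0$. Lemma \ref{lem-bu} and analyticity then give $v(\cdot,t)\equiv0$ for some $t<0$, which contradicts $u(0,t)>0$. This proves the first claim.

It also provides $x_0>r_0^n$ such that $v(\pm x_0,t)\ne0$ for $t$ near $0$. Sturm's theorem on $[-x_0,x_0]$ bounds the number of zeros of $f_r$, and Rolle's theorem bounds that of $f$.
\end{proof}

\subsection{Blowups of the Area Function}

We first show that no part of a blowup of $f$ is lost in the neck.

\begin{lemma}[Compactness]\label{lem-compact}
Let $\lambda_i\to0$, $t_i\to0$ and $a(t_i)=o(\lambda_i)$. Assume either that $t_i=0$ and $I=(-\infty,0]$, or that $t_i/\lambda_i^2\to-\infty$ and $I=\R$. Suppose that for some constants $M_i\neq0$ the functions
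\[
F_i(r,t)=f(\lambda_ir,t_i+\lambda_i^2t)/M_i
\]
are locally uniformly bounded on $[0,\infty)\times I$. Then a subsequence converges, locally smoothly for $r>0$, to a smooth radial solution $F$ of the heat equation on $\R^n\times I$. Moreover, $\limsup|F_i(r_i,t_i')|\le|F(0,t')|$ whenever $(r_i,t_i')\to(0,t')$.
\end{lemma}

\begin{proof}
The rescaled neck sizes $a_i(t)$ tend to zero locally uniformly, because $\frac d{dt}a^2\to0$. So Schauder estimates give a limit $F$ which solves the heat equation for $r>0$. It is locally bounded and $n\ge2$, so the singularity along $r=0$ is removable.

For the last claim, consider on $[0,\delta]\times[t'-\delta,t'+\delta]$ the function
\begin{equation}\label{eq-bump}
B(r,t)=C\exp\Big(-\frac{t-t'+\delta}{2\delta^2}\Big)\cos\frac r\delta .
\end{equation}
It satisfies $B_r\le0$, and $\cP B>0$ when $\frac34\le b\le1$. Fix $\eta>0$. With $C$ independent of $\delta$, the inequality $|F_i|<|F(0,t')|+\eta+B$ holds on $\{t=t'-\delta\}$ and on $\{r=\delta\}$, for small $\delta$ and large $i$. It cannot first fail where $r>2a_i$, by the maximum principle. It cannot first fail where $r\le2a_i$ either, since $|F_i|$ is strictly increasing on $[0,3a_i]$. So it holds throughout. Now let $\delta\to0$ and $\eta\to0$.
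\end{proof}

\begin{proposition}[Finite Order of Vanishing]\label{prop-finite}
There is $d$ such that $m(\rho)/\rho^d$ is unbounded as $\rho\to0$.
\end{proposition}

\begin{proof}
Suppose not. We will find times at which $f$ has arbitrarily many zeros.

\emph{Step 1: choice of points.} For large $d$ put $\Phi=r^2/s+d\log s$. Since $|f|\le C_d(r^2+s)^{d+1}$, we have $|f|e^{-\Phi}\le C_d's$. So $|f|e^{-\Phi}$ attains its maximum over $Q_{r_0}\cap\{t<0\}$ at some point $(r_d,t_d)$, with $r_d>0$ and $s_d=-t_d>0$.

Choose $r_1<r_0$ with $f(r_1,0)\ne0$. Evaluating at $r=r_1$, $s=r_1^2/d$ shows that the maximum is at least $c\,(d/er_1^2)^d$. On the other hand, $e^{-\Phi}\le\min\{s^{-d},(d/er^2)^d\}$. Hence $s_d\to0$ and $\limsup r_d\le r_1$ as $d\to\infty$. By Proposition \ref{prop-zeros}, $r_d\to0$.

At the maximum, $rf_r/f=2r^2/s$. For fixed $R$ and $r\le Ra$, the right side tends to zero as $t\to0$, while the left side is bounded below by Lemma \ref{lem-f}(a). Therefore $r_d/a(t_d)\to\infty$.

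\emph{Step 2: rescaling.} Define $\lambda=\lambda_d$ by
\[
\lambda^{-2}=(\Phi_r^2-\Phi_t)(r_d,t_d)=3r_d^2/s_d^2+d/s_d .
\]
Then $\lambda^2\le s_d/d$. Along a subsequence $\lambda\Phi_r(r_d,t_d)$ has a finite limit $k$. The rescaled second derivatives of $\Phi$ are $O(1/d)$, so locally uniformly on $\R^2$,
\[
\Phi(r_d+\lambda x,t_d+\lambda^2t)-\Phi(r_d,t_d)\to kx+(k^2-1)t .
\]

Suppose that $r_d/\lambda\to\infty$. Then $f(r_d+\lambda x,t_d+\lambda^2t)/f(r_d,t_d)$ subconverges to a solution $F_0$ of the heat equation on $\R\times\R$, with $F_0(0,0)=1$ and $|F_0|\le e^{kx+(k^2-1)t}$. The Galilean transform $F(x,t)=e^{-kx+k^2t}F_0(x-2kt,t)$ is a nonzero solution with $|F|\le e^{-t}$.

Otherwise we may assume that $r_d/\lambda$ is bounded. Then $k=0$ and $a(t_d)=o(\lambda)$. Lemma \ref{lem-compact} gives a nonzero radial solution $F$ on $\R^n\times\R$, again with $|F|\le e^{-t}$.

\emph{Step 3: the limit oscillates.} The spatial Fourier transform of $F$ satisfies $\hat F(\xi,t)=e^{-|\xi|^2(t-t')}\hat F(\xi,t')$. Letting $t'\to-\infty$ shows that it vanishes for $|\xi|>1$, and letting $t\to+\infty$ shows that it vanishes for $|\xi|<1$. A distribution supported on the unit sphere is annihilated by a power of $|\xi|^2-1$. So $e^tF$ is a polynomial in $t$, and being bounded it is independent of $t$. Thus $\Delta F+F=0$.

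Hence $F(\cdot,0)$ is a nonzero sinusoid or radial Bessel function, and it changes sign infinitely often. The number of zeros of $f(\cdot,t_d)$ is therefore unbounded, contrary to Proposition \ref{prop-zeros}.
\end{proof}

Let $P_K(r,t)=s^K\varphi_K(r/\sqrt s)$ be the radial caloric polynomial of parabolic degree $2K$, normalised by $\varphi_K(0)=1$. The function $\varphi_K(y)$ is a multiple of the Laguerre polynomial $L_K^{(n/2-1)}(y^2/4)$. It has exactly $K$ positive zeros, all simple, and its leading coefficient has sign $(-1)^K$. Every radial caloric polynomial is a linear combination of the $P_K$.

\begin{theorem}[The Order of a Singularity]\label{thm-order}
There are an integer $K\ge1$ and a constant $\bar c\ne0$ such that, as $\rho\to0$,
\[
f(\rho r,\rho^2t)/m(\rho)\to\bar c\,P_K(r,t)
\]
locally smoothly on $\{r>0,\ t\le0\}$. For each $\eta>0$,
\begin{equation}\label{eq-potter}
C_\eta^{-1}L^{2K-\eta}\le\frac{m(L\rho)}{m(\rho)}\le C_\eta L^{2K+\eta}\qquad(\rho\le L\rho\le r_0).
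\end{equation}
\end{theorem}

\begin{proof}
This is a version of the usual three-annulus argument. By Lemma \ref{lem-compact}, suprema over the sets $Q_L$ pass to the limit in any locally bounded blowup of $f$ at $(0,0)$. Recall also that an ancient solution of the heat equation with polynomial growth is a polynomial.

Let $d_*=\sup\{d:m(\rho)=O(\rho^d)\}$, so that $2\le d_*<\infty$. Fix $d>0$ which is not an even integer, and put $\psi(\sigma)=m(\sigma)/\sigma^d$. We observe:
\begin{itemize}
\item[$(*)$] There is no sequence $\sigma_i\to0$ such that, for every $L>0$, $\psi(L\sigma_i)\le\psi(\sigma_i)$ for large $i$.
\end{itemize}
Indeed, the blowup at the scales $\sigma_i$ would be a nonzero radial caloric polynomial $F$ with $\sup_{Q_L}|F|\le L^d$ for all $L>0$. It would then be homogeneous of degree $d$.

Suppose that $d>d_*$, and let $\sigma$ maximise $\psi$ on $[\rho,r_0]$. Then $\sigma\to0$ as $\rho\to0$, and $\sigma\le C\rho$ by $(*)$. Blowups at the scales $\sigma$ are nonzero polynomials, so $m(\rho)\ge c\,m(\sigma)$. Hence $m(L\rho)\le CL^dm(\rho)$ for $1\le L\le r_0/\rho$.

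Suppose that $d<d_*$. Then $\psi(\sigma)\to0$ as $\sigma\to0$, so some $\sigma$ maximises $\psi$ on $(0,\rho]$, and $\sigma\ge c\rho$ by $(*)$. Hence $m(L\rho)\le CL^dm(\rho)$ for $L\le1$.

Thus the functions $f(\rho r,\rho^2t)/m(\rho)$ are locally bounded. Each of their limits is a radial caloric polynomial, homogeneous of degree $d_*$, whose modulus has supremum $1$ on $Q_1$. So $d_*=2K$, and there are only two possible limits, which differ by a sign. By continuity in $\rho$, only one of them occurs.
\end{proof}

\section{Analysis of the Neck}\label{sec-neck}

In this section we prove Theorems \ref{thm-rates} and \ref{thm-H}. We first estimate how far (\ref{eq-f}) is from the heat equation, then express $a(t)$ in terms of $m$, and finally derive an ODE. Put $h(\rho)=\sqrt{m(\rho)}$, and at time $t=-s$ write
\[
h=h(\sqrt s),\qquad \ve=h/\sqrt s,\qquad \ell=\log(1/\ve),\qquad y=r/\sqrt s .
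\]
Then $\ve\to0$, and $\ve=s^{(K-1)/2+o(1)}$ by (\ref{eq-potter}). Also $a\le Ch$, because $f(a,t)=\frac\pi{2n}a^2$. From now on $\Delta$ is the radial Laplacian of $\R^n$.

\subsection{Estimates Outside the Neck}

\begin{lemma}[Decay of the Slopes]\label{lem-decay}
Let $\nu=n-\frac12$. If $R$ is large and $r_0$ is small, then on $Q_{r_0}\cap\{r\ge Ra,\ t<0\}$,
\begin{align}
|p_\pm|&\le C\big(h(\varrho)/r\big)^\nu+Cr,\label{eq-pdecay}\\
|f_t-\Delta f|&\le C\big(h(\varrho)/r\big)^{2n+1}+Ch(\varrho)^2 .\label{eq-error}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq-branch}), $p=p_\pm$ solves $r^2p_t=(D-2)\big(np+Dp/(1+p^2)\big)$. Since $Dp$ is bounded, this is a linear equation
\[
r^2p_t=(1+e_1)D^2p+(n-2+e_2)Dp-2np,\qquad |e_1|+|e_2|\le C|p| .
\]
By (\ref{eq-p}), the $e_j$ are as small as we wish. For $\sigma>0$ put
\[
W_\sigma=r\Big(r^2+\tfrac1{4n}(t+\sigma^2)_+\Big)^{-(\nu+1)/2}.
\]
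Then $DW_\sigma=kW_\sigma$ for a function $k$ with $-\nu\le k\le1$ and $-C\le Dk\le0$. Hence
\[
\big(D^2+(n-2)D-2n\big)W_\sigma\le(k-2)(k+n)W_\sigma\le-\tfrac12W_\sigma,\qquad r^2\partial_tW_\sigma\ge-\tfrac14W_\sigma .
\]
So $W_\sigma$ is a supersolution, and so is $r$. With $\sigma_j=2^{-j}r_0$, let
\[
W=r+\sum_{j\ge0}h(\sigma_j)^\nu\,W_{\sigma_j}.
\]
On $r=Ra(t)$, the term with $\sigma_j\le\sqrt s<2\sigma_j$ equals $(h(\sigma_j)/Ra)^\nu\ge c$. On the rest of the parabolic boundary, $W\ge r\ge c$. The maximum principle gives $|p|\le CW$.

By (\ref{eq-potter}), the terms with $\sigma_j\le2\varrho$ add up to at most $C(h(\varrho)/r)^\nu$. The others add up to at most
\[
Cr\sum_{\sigma_j>2\varrho}\big(h(\sigma_j)/\sigma_j\big)^\nu\sigma_j^{-1}.
\]
If $K=1$, this is at most $C(h(\varrho)/\varrho)^\nu\,r/\varrho$ by (\ref{eq-potter}). If $K\ge2$, it is at most $Cr$, because $h(\sigma)/\sigma\le C\sigma^{3/4}$ and $\nu\ge\frac32$. This proves (\ref{eq-pdecay}).

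Finally, $f_t-\Delta f=(b-1)(f_{rr}-f_r/r)$. So (\ref{eq-error}) follows from (\ref{eq-pdecay}) and (\ref{eq-schauder}).
\end{proof}

\begin{lemma}[Oscillation of the Angle]\label{lem-osc}
For small $s$ we have $\omega(\sqrt s,t)\le C\ve^{1/(2K)}$.
\end{lemma}

\begin{proof}
Consider the flow at time $2t$, keeping the notation $y=r/\sqrt s$, and let $\theta_0=\theta_+(\sqrt s,2t)$. At $y=1$ we have $|\theta_+-\theta_-|=|f_t|\le C\ve^2$. Integrating (\ref{eq-pdecay}), and using (\ref{eq-branch}) and (\ref{eq-potter}), we find
\[
|\theta_\pm-\theta_0|\le C(\ve^{\nu/2}+\sqrt s)(1+y)^C\qquad\text{for }\ve^{1/2}\le y\le r_0/\sqrt s .
\]
Apply the monotonicity formula to $(\theta-\theta_0)^2$ on the flow $\Sigma$ of Proposition \ref{prop-angle}, centred at a point of $\Sigma_t$ with $r\le C\sqrt s$. At time $2t$, the region $y\le\ve^{1/2}$ has Gaussian measure $O(\ve^{n/2})$, and the region $r\ge r_0$ has Gaussian measure $O(e^{-c/s})$. We obtain $\omega(\sqrt s,t)^2\le C(\ve+s)$. Finally, $s\le\ve^{1/K}$ for small $s$.
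\end{proof}

We will match the neck to the outer region at the radius
\[
r_*:=\ve^{-\kappa}h,\qquad y_*:=r_*/\sqrt s=\ve^{1-\kappa},\qquad\text{where }\kappa:=\frac1{2K(n+1)} .
\]
By Lemma \ref{lem-osc}, the errors in Lemma \ref{lem-f}(a) are small up to this radius:
\begin{equation}\label{eq-rstar}
\omega r_*^2\le C\ve^\kappa h^2,\qquad \omega r_*^n\le C\ve^\kappa h^n .
\end{equation}

\subsection{The Size of the Neck}

\begin{proposition}[Matching]\label{prop-match}
We have $\bar c>0$, and as $t\to0$,
\[
\bar c\,h^2\sim\beta_na^2\quad(n\ge3),\qquad\qquad \bar c\,h^2\sim\ell a^2\quad(n=2).
\]
Moreover, there is $\delta>0$ such that $f>0$ for $0<r\le\delta\sqrt s$ when $s$ is small.
\end{proposition}

\begin{proof}
Fix a small $s$, and freeze $h,\ve,\ell,y_*$ at their values at time $-s$. For $t\in[-2,-1]$ put
\[
F(y,t)=f(\sqrt s\,y,st)/h^2,\qquad E(t)=a(st)^2/h^2\le C .
\]
All limits below are as $s\to0$, uniformly in $t$. We read off a boundary condition at $y=y_*$ from Lemma \ref{lem-f}(a), (\ref{eq-fbar}) and (\ref{eq-rstar}).

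If $n\ge3$, then $F=\beta_nE+o(1)$ and $yF_y=o(1)$ at $y_*$. Set
\[
\mathcal B=-y\partial_y,\qquad \Psi=1,\qquad S=(y_*/y)^{1/2}.
\]

If $n=2$, then at $y_*$ we have $F=E\big(\kappa\ell-\frac12\log E+c_0\big)+o(1)$ and $yF_y=E+O(\ve^\kappa)$. Since $F$ is bounded, $E=O(1/\ell)$, and so $F=\kappa\ell E+o(1)$ at $y_*$. Set
\[
\mathcal B=1-\kappa\ell\,y\partial_y,\qquad \Psi=\ell^{-1}\log(y/\ve),\qquad S=2-\ve/y-y .
\]
Here (\ref{eq-powers}) gives $\cP S\ge\frac14y^{-2}(\ve/y+y)$. By (\ref{eq-pdecay}), $|\cP\Psi|=2(1-b)/(\ell y^2)\le C\ell^{-1}\cP S$ on $[y_*,1]$.

In both cases, then, $0<S\le2$, $\cP S>0$ and $\cP\Psi=o(\cP S)$ on $[y_*,1]$. At $y_*$ we have $\mathcal BF=o(1)$, $\mathcal B\Psi=0$ and $\mathcal BS\ge\frac12$. For each fixed $y>0$, $\Psi(y)\to1$.

Fix $\eta>0$, and let $B$ be the function (\ref{eq-bump}) with $t'=-1$. If $\delta$ is small, and then $s$ is small, we claim that
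\begin{equation}\label{eq-match}
|F-\bar c\,\Psi|<\eta(1+S)+B\qquad\text{on }[y_*,\delta]\times[-1-\delta,-1].
\end{equation}
This holds at the initial time by the choice of $B$. It holds at $y=\delta$ by Theorem \ref{thm-order}, since $P_K(0,-1)=1$. The two functions $Z=\eta(1+S)+B\pm(F-\bar c\,\Psi)$ satisfy $\cP Z>0$, and $\mathcal BZ>0$ at $y_*$. So neither has a first zero in the interior or at $y_*$, which proves (\ref{eq-match}).

At $t=-1$ the right side of (\ref{eq-match}) is at most $3\eta+Ce^{-1/(2\delta)}$, which is arbitrarily small. Evaluating at $y_*$ gives $\beta_nE(-1)\to\bar c$ if $n\ge3$, and $\ell E(-1)\to\bar c$ if $n=2$. In particular $\bar c>0$.

Since $\Psi\ge\kappa$, (\ref{eq-match}) also shows that $F(\cdot,-1)>0$ on $[y_*,\delta]$ for suitable fixed $\eta$ and $\delta$. For $r\le r_*$, positivity follows from Lemma \ref{lem-f}(a), because $\omega r_*^2=o(a^2)$.
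\end{proof}

\begin{corollary}[The Order Counts Zeros]\label{cor-count}
Let $r_1>0$ be sufficiently small. Then $(-1)^Kf(r,0)>0$ on $(0,r_1]$. For $t<0$ near $0$, the function $f(\cdot,t)$ has exactly $K$ zeros in $(0,r_1]$. They are simple, and each is $O(\sqrt s)$.
\end{corollary}

\begin{proof}
Let $L$ exceed the zeros of $\varphi_K$. For $y\le\delta$ use Proposition \ref{prop-match}. For $\delta\le y\le L$ use Theorem \ref{thm-order} with $\rho=\sqrt s$. For $r\ge L\sqrt s$ use it with $\rho=r$, noting that $(-1)^KP_K(1,t)>0$ for $-L^{-2}\le t\le0$.
\end{proof}

\subsection{The Blowup Rates}

Let $N_K=\int_0^\infty\varphi_K^2e^{-y^2/4}y^{n-1}dy$. For a function $\varphi(y)$ put $z=\varphi(y)e^{-y^2/4}$ and
\[
I_\varphi(t)=N_K^{-1}s^{-K-n/2}\int_0^{r_0}fz\,r^{n-1}dr .
\]
The coefficient of $P_K$ in $f$ is $\alpha:=I_{\varphi_K}$. By Theorem \ref{thm-order} and dominated convergence,
\begin{equation}\label{eq-alpha}
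\alpha s^K\sim\bar c\,h^2,\qquad\text{and so}\qquad \alpha=s^{o(1)} .
\end{equation}
Let $\mathcal L=\Delta-\frac y2\partial_y+K$, acting on functions of $y$, so that $\mathcal L\varphi_K=0$. Differentiating $I_\varphi$ and integrating by parts gives
\begin{equation}\label{eq-identity}
\begin{split}
N_Ks^{K+n/2}\big(I_\varphi'-s^{-1}I_{\mathcal L\varphi}\big)={}&\int_0^{r_*}(f_tz+f_rz_r)\,r^{n-1}dr-\big(r^{n-1}f_rz\big)\big|_{r=r_*}\\
&+\int_{r_*}^{r_0}(f_t-\Delta f)\,z\,r^{n-1}dr+O(e^{-c/s}).
\end{split}
\end{equation}
This holds for even polynomials $\varphi$. Since $f=O(r^2)$, it also holds for their products with $\log y$. Below, a dot denotes $d/d\tau=s\,d/dt$.

\begin{lemma}[Flux Through the Neck]\label{lem-flux}
We have
\[
N_K\,\dot\alpha=-\tfrac2n\,s^{1-K-n/2}\big(a^n+O(\ve^\kappa h^n)\big)+O(s\alpha).
\]
\end{lemma}

\begin{proof}
Take $\varphi=\varphi_K$ in (\ref{eq-identity}), so that $z=1+O(y^2)$. On $[0,r_*]$ we have $|f_t|\le\omega$ and $r^{n-1}|f_r|\le Ch^n$, by Lemma \ref{lem-f}(a) and (\ref{eq-rstar}). So the first integral is $O(\ve^\kappa h^n)$. For the same reasons, $r^{n-1}f_rz=\frac2na^n+O(\ve^\kappa h^n)$ at $r_*$. By (\ref{eq-error}) and (\ref{eq-potter}), the last integral is $O(\ve^\kappa h^n+h^2s^{n/2})$. Now use (\ref{eq-alpha}).
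\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rates} for $n\ge3$]
By Proposition \ref{prop-match} and (\ref{eq-alpha}), $\beta_na^2\sim\alpha s^K$ and $h\asymp a$. So Lemma \ref{lem-flux} reads
\[
\dot\alpha=-\frac{2+o(1)}{nN_K}\Big(\frac\alpha{\beta_n}\Big)^{n/2}s^{(K-1)(n-2)/2}+O(s\alpha).
\]
If $K\ge2$, then $\dot\alpha/\alpha$ decays exponentially in $\tau$. Hence $\alpha$ has a finite positive limit, as claimed.

If $K=1$, the last term is negligible because $\alpha=s^{o(1)}$. We have $\varphi_1=1-y^2/(2n)$ and $nN_1=2^n\Gamma(n/2)$. Therefore
\[
\frac d{d\tau}\Big(\frac\alpha{\beta_n}\Big)^{1-n/2}\to\frac{n-2}{2^n\Gamma(n/2)\beta_n}=c_n^{2-n}.
\]
Integrating, $(a/\sqrt s)^{2-n}\sim c_n^{2-n}\tau$.
\end{proof}

In dimension two, a relative error $o(1)$ in the ODE would be too large. We remove it with a second test function.

\begin{proof}[Proof of Theorem \ref{thm-rates} for $n=2$]
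Now $N_K=2$. Proposition \ref{prop-match}, Lemma \ref{lem-flux} and (\ref{eq-alpha}) give
\begin{equation}\label{eq-first}
\ell a^2\sim\alpha s^K,\qquad 2\ell=(K-1)\tau-\log\alpha+O(1),\qquad \dot\alpha=-\tfrac12s^{-K}a^2\big(1+O(\ve^{\kappa/2})\big).
\end{equation}
In particular, $\dot\alpha/\alpha\sim-1/(2\ell)$.

We have $\mathcal L(\varphi_K\log y)=2\varphi_K'/y-\frac12\varphi_K$, and $\mathcal L$ is invertible on even polynomials of degree less than $2K$. So there is a unique even polynomial $q$ such that $\tilde\varphi=\varphi_K\log y+q$ satisfies
\[
\mathcal L\tilde\varphi=-\tfrac12\varphi_K,\qquad \int_0^\infty\tilde\varphi\,\varphi_K\,e^{-y^2/4}\,y\,dy=0 .
\]
Put $g=I_{\tilde\varphi}$. By the orthogonality and dominated convergence, $g=o(\alpha)$.

Take $\varphi=\tilde\varphi$ in (\ref{eq-identity}). Then $z=\log y+q(0)+O(y^2|\log y|)$ and $rz_r=1+O(y^2|\log y|)$ for small $y$. The errors estimated in Lemma \ref{lem-flux} grow by at most a factor $C\ell$, so they are $o(a^2)$. By (\ref{eq-fbar}), the right side of (\ref{eq-identity}) therefore equals
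\[
f(r_*)-r_*f_r(r_*)\big(\log y_*+q(0)\big)+o(a^2)=a^2\Big(\log\frac{\sqrt s}a+c_0-q(0)+o(1)\Big).
\]
The left side is $s^K(2\dot g+\alpha)$. Using the last formula of (\ref{eq-first}), and writing $c_*=2c_0-2q(0)$, we obtain
\begin{equation}\label{eq-second}
1+\frac{2\dot g}\alpha=-\frac{\dot\alpha}\alpha\Big(\log\frac s{a^2}+c_*+o(1)\Big).
\end{equation}

\emph{The case $K\ge2$.} Here $\dot\alpha/\alpha\sim-1/((K-1)\tau)$. So $\log\alpha=O(\log\tau)$, and $\log(s/a^2)=(K-1)\tau+O(\log\tau)$. Dividing (\ref{eq-second}) by $\tau$ gives
\[
(K-1)\frac{\dot\alpha}\alpha+\frac1\tau=-\frac d{d\tau}\Big(\frac{2g}{\alpha\tau}\Big)+O\Big(\frac{\log\tau}{\tau^2}\Big).
\]
Thus $\alpha^{K-1}\tau$ has a finite positive limit. By (\ref{eq-first}), $a^2\sim c^2s^K\tau^{-K/(K-1)}$ for some $c>0$.

\emph{The case $K=1$.} Put $X=-\log\alpha$, which increases to infinity. By (\ref{eq-first}), $\log(s/a^2)=X+\log(X/2)+o(1)$. Also $\dot g/\alpha=\frac d{d\tau}(g/\alpha)+o(\dot X)$. Integrating (\ref{eq-second}),
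\[
\tau=\tfrac12X^2+X\log(X/2)+(c_*-1)X+o(X).
\]
Taking square roots,
\[
\log(s/a^2)=\sqrt{2\tau}+1-c_*+o(1).
\]
It remains to compute $c_*$. We have $\varphi_1=1-y^2/4$ and $q=1+k\varphi_1$ for a constant $k$. Substituting $\xi=y^2/4$ in the orthogonality condition,
\[
k=-\tfrac12\int_0^\infty(1-\xi)^2\log(4\xi)\,e^{-\xi}\,d\xi=-\log2-\tfrac12(1-\gamma_E).
\]
Hence $c_*=3\log2-\gamma_E$, and $a^2\sim8e^{-1-\gamma_E}\,s\,e^{-\sqrt{2\tau}}$.
\end{proof}

\subsection{The Mean Curvature}

The next proof combines a barrier with a blowup and Liouville argument. Arguments of the latter type are also used in \cite{SS2}.

\begin{proof}[Proof of Theorem \ref{thm-H}]
If $\vec H$ is bounded, then $a\le Cs$, and so $K\ge2$.

Conversely, let $K\ge2$, so that $a\le Cs$. We may assume $G=\SO(n)$, as $|\vec H|=|\nabla\theta|$ depends only on the profile curve. Put $\Theta=\theta_+-\theta_-=f_t$. Let $\psi=1$ if $n\ge3$, and $\psi=\log(r/a)$ if $n=2$. Fix a large $R$ and define
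\[
\cN(t)=\max\Big\{\sup_{L_t}|\vec H|,\ \sup_{Ra\le r\le\sqrt s}\frac{|\Theta|}{a\psi}\Big\}.
\]
Suppose that $\cN$ is unbounded. Choose $t_i\to0$ with $\cN_i=\cN(t_i)\to\infty$ and $\cN\le2\cN_i$ on $[-r_0^2,t_i]$. Write $a_i=a(t_i)$. By Theorem \ref{thm-rates}, $a\asymp a_i$ on $[2t_i,t_i]$.

\emph{Step 1: blowups of the angle.} Let $t_i'\in[2t_i,t_i]$ and $a(t_i')\le\lambda_i\to0$. Rescale the flow by $\lambda_i^{-1}$ about $(0,t_i')$. After subtracting constants, $\theta/(\cN_i\lambda_i)$ subconverges to an invariant ancient solution $\vartheta$ of the heat equation, with bounded gradient.

If $\lambda_i/a_i\to\infty$, we take this limit on each of two punctured planes. The punctures are removable, so $\vartheta$ is affine and radial, and hence constant.

If $\lambda_i=a(t_i')$, the limit is taken on the static neck $L^\infty$. As in \cite{CM}, iterating the reverse Poincar\'e inequality bounds the integral of $|\partial_t^j\vartheta|^2$ over a parabolic ball of large radius $\rho$ by $C_j\rho^{n+4-4j}$. So $\vartheta$ is a polynomial in $t$. Its gradient is bounded, and so is independent of $t$. Thus $\Delta\vartheta=\vartheta_t$ is constant, and the constant is zero by the divergence theorem. Therefore $\vartheta$ is a constant plus a multiple of the odd harmonic function $\pm\int_1^r\rho\,(\rho^{2n}-1)^{-1/2}d\rho$.

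We draw two conclusions. First, there is a constant $k=k(R)>0$ such that
\begin{equation}\label{eq-robin}
k\Theta-r\Theta_r=o(\cN_ia_i)\qquad\text{on }r=Ra(t),\ t\in[2t_i,t_i].
\end{equation}
Second, if $\Theta(Ra_i,t_i)=o(\cN_ia_i)$, then $\sup_{L_{t_i}}|\vec H|=o(\cN_i)$. To reach a contradiction it is therefore enough to show that $F:=\Theta/(\cN_ia_i)$ is $o(\psi)$ at time $t_i$, uniformly for $Ra_i\le r\le\sqrt{-t_i}$.

\emph{Step 2: a barrier.} Rescale so that $t_i=-1$. Let $y$ be the new radial variable, and let $\hat a=a_i/\sqrt{-t_i}$. By (\ref{eq-schauder}), Proposition \ref{prop-match} and the bound $a\le Cs$, we have $|F|\le C_\delta\psi/\cN_i$ for $\delta\le y\le1$ and $t\in[-2,-1]$.

Let $\cP_\pm$ be the operator (\ref{eq-f}) with $b$ replaced by $b_\pm=(1+p_\pm^2)^{-1}$. By (\ref{eq-branch}), $\cP_\pm\theta_\pm=0$. In the original variables, this gives
\[
\cP_+\Theta=(b_+-b_-)\,r\partial_r(r^{-1}\partial_r\theta_-).
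\]
By (\ref{eq-p}), (\ref{eq-schauder}) and Lemma \ref{lem-osc}, $|b_+-b_-|\le|p_++p_-||p_+-p_-|\le C\omega h^2/r^2=o(a_i^2/r^2)$. The second factor is $O(\cN_i/r)$ by interior estimates. So in the new variables, $\cP_+F=o(\hat a\,y^{-3})$.

Fix small $\eta,\delta>0$, and let $B$ be the function (\ref{eq-bump}) with $t'=-1$. If $n\ge3$, put $W=\eta\big(1+(\hat a/y)^{1/2}\big)+B$. If $n=2$, put
\[
W=(\eta+B)\Psi,\qquad \Psi=1+3/k+\ell\big(1-(\hat a/y)^{1/\ell}\big)-\hat a/y ,
\]
with $\ell$ evaluated at $t_i$. In the latter case $\Psi\asymp\psi$ and $0\le y\Psi_y\le2$. Moreover $1-b_+\le C(a/r)^4+o(1/\ell)$ by (\ref{eq-p}), so (\ref{eq-powers}) gives $\cP_+\Psi\ge\frac18\hat a\,y^{-3}$ when $R$ is large. The cross term $-2b_+B_y\Psi_y$ in $\cP_+W$ is nonnegative.

In both cases, $\cP_+W\ge c\eta\,\hat a\,y^{-3}$, and $kW-yW_y\ge c\eta$ on the inner boundary $r=Ra(t)$. For large $i$ we also have $|F|<W$ at $y=\delta$. The same holds at $t=-1-\delta$, since $|F|\le C\psi$. By (\ref{eq-robin}) and the maximum principle, $|F|\le W\le C(\eta+e^{-1/(2\delta)})\psi$ for $y\le\delta$ at $t=-1$. As $C$ is independent of $\eta$ and $\delta$, this completes the proof.
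\end{proof}

\section{Existence of Singularities with Prescribed Rates}\label{sec-exist}

By Corollary \ref{cor-count}, to prove Theorem \ref{thm-exist} we must make $K$ zeros of $f$ reach the origin together. Like the construction in \cite{SS2}, ours uses a topological argument on a finite-dimensional family of initial conditions. We apply it to the heights of the nodal intervals of $f$, so that no spectral estimates are needed.

\begin{proof}[Proof of Theorem \ref{thm-exist}]
Equation (\ref{eq-curve}) does not depend on $G$, and any two lines at distance $1$ from the origin differ by a rotation. So it suffices to find one solution of (\ref{eq-u}) with small angle and order $K$.

\emph{Step 1: initial conditions.} Let $\chi_0,\dots,\chi_K$ be a smooth partition of unity on $[0,\infty)$, with $\chi_0=1$ on $[0,1]$ and $\chi_K=1$ on $[K+1,\infty)$. On $(j,j+1)$, for $1\le j\le K$, we require that $\chi_{j-1}+\chi_j=1$ and $\chi_j'>0$. Let $\triangle$ be the simplex of points $q=(q_0,\dots,q_{K-1})$ with $q_j\ge0$ and $\sum q_j=1$, and put $q_K=1$. For a small fixed $\sigma>0$, and $q$ in the interior of $\triangle$, set
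\[
f(r,0)=\chi_0(r)\,a^2\bar f(r/a)+\sigma r^2\sum_{j=1}^K(-1)^jq_j\chi_j(r),\qquad a=\sigma q_0 .
\]
This is the area function of the curve which equals $\{\operatorname{Im}w=a^n\}$ in $D_1$ and has $\phi_+=-\phi_-=f_r/(2r)$ outside $D_1$. The curve is a smooth graph with $|\theta|\le C\sigma$. The flow preserves this bound, so Lemma \ref{lem-f} applies at all radii and times.

The function $\bar f(\rho)/\rho^2$ is nonincreasing. Hence $(-1)^jf(r,0)/r^2$ has positive derivative on $(j,j+1)$. So $f(\cdot,0)$ has exactly $K$ positive zeros, one in each of these intervals, and they are simple.

\emph{Step 2: a time limit.} Choose $C_0>0$, independent of $q$, such that
\[
Y:=(-1)^Kf-\sigma(r^2+2nt)+C_0
\]
is nonnegative at $t=0$. Put $t^\sharp=C_0/(2n\sigma)$. We have $\cP Y=0$ for $r\ge2a$. For $r\le3a$ and $t\le t^\sharp$, Lemma \ref{lem-f}(a) gives $Y\ge0$ if $K$ is even, and $Y_r\le-cr$ if $K$ is odd. Apply the maximum principle to $Y+\eta e^{Ct}(1+r^4)$ and let $\eta\to0$. This shows that $Y\ge0$ for $t\le t^\sharp$, as long as the flow exists. So the zeros of $f$ stay in a fixed bounded interval, and there are no positive zeros at time $t^\sharp$.

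Let $t_*(q)\le t^\sharp$ be the supremum of the times up to which the flow is smooth and $f$ has $K$ positive zeros. By Sturm's theorem the zeros are simple for $t<t_*$. By Lemma \ref{lem-wp}(c), the set $\{(q,t):t<t_*(q)\}$ is relatively open. On this set, let $M_0,\dots,M_{K-1}$ be the maxima of $|f|$ over the $K$ bounded nodal intervals, in order. These are continuous in $(q,t)$. They are nonincreasing in $t$ by the maximum principle, and $\pi$-Lipschitz in $t$ because $f_t=\theta_+-\theta_-$. Also $a^2\le CM_0$.

We claim that $\min_jM_j\to0$ as $t\to t_*$. If $t_*$ is the singular time, then $M_0\to0$ by Corollary \ref{cor-count}. If it is not, and all $M_j$ were bounded below, then $f$ would have $K$ sign changes at time $t_*$ and shortly afterwards. This contradicts the definition of $t_*$.

\emph{Step 3: the topological argument.} For small $\delta>0$, let $t_\delta(q)<t_*(q)$ be the first time at which $e^{-t}\min_jM_j\le\delta$. By strict monotonicity, $t_\delta$ is continuous. The functions
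\[
M_j(q,0)=\max_{[j,j+2]}(-1)^jf(\cdot,0)
\]
extend continuously to $\triangle$, and $M_j(q,0)=0$ exactly when $q_j=0$. So $t_\delta=0$ near $\partial\triangle$, and
\[
q\longmapsto\frac{(M_0,\dots,M_{K-1})}{M_0+\dots+M_{K-1}}\big(q,t_\delta(q)\big)
\]
is a continuous map of $\triangle$ to itself which preserves every face. Such a map is onto. Choose a preimage $q^\delta$ of the barycentre; it lies in the interior. For the corresponding flow $u^\delta$, all the $M_j$ are equal at time $t_\delta=t_\delta(q^\delta)$. Therefore
\begin{equation}\label{eq-heights}
M_j^\delta(t)\le C\delta+\pi(t_\delta-t)\qquad(0\le t\le t_\delta,\ 0\le j<K).
\end{equation}
Since $\max_jM_j(q,0)\ge c$ on $\triangle$, the times $t_\delta$ are bounded below.

By Lemma \ref{lem-est}, along a sequence $\delta\to0$ we have $t_\delta\to t_0>0$ and $u^\delta\to u$ locally uniformly on $\R\times[0,t_0)$. The convergence is smooth where $t>0$ and $w\ne0$. From now on $f$ and $a$ refer to the limit $u$. Each $f(\cdot,t)$ has at most $K$ sign changes, and is nonzero for large $r$ by Step 2.

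\emph{Step 4: $a$ does not vanish on any open interval of times.} Suppose that it does. On that interval $\cP f=0$ for all $r>0$. Choose a time $t_1$ in the interval at which the number of sign changes is largest. These sign changes persist at nearby times, and there can be no others. So $f$ has one weak sign on $(0,r_1]$ for all $t$ near $t_1$, for some $r_1$ with $f(r_1,t_1)\neq0$. By the strong maximum principle, $f$ has no zeros there.

For small $r_2$, the function $r-(t_1-t)/r_2$ is a subsolution on $(0,r_2]\times[t_1-r_2^2,t_1]$. It is nonpositive at $r=0$ and at the initial time. So a small positive multiple of it lies below $|f|$. This gives $|f(r,t_1)|\ge cr$, which contradicts $|f|\le\frac\pi{2n}r^2$.

\emph{Step 5: the limit has order $K$.} Choose $t_1\in(0,t_0)$ with $a(t_1)>0$. By (\ref{eq-heights}), $a^2\le C(t_0-t)$. So $u$ is a smooth flow on some interval $[t_1,T)$, with a singularity at a time $T\le t_0$. Let $K'$ be its order.

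By Corollary \ref{cor-count}, for $t$ near $T$ the function $f(\cdot,t)$ changes sign at a radius $O(\sqrt{T-t})$. Hence $\limsup_\delta M_0^\delta(t)\le C(T-t)$. As $M_0^\delta$ is nonincreasing, $a=0$ on $[T,t_0)$. By Step 4, $T=t_0$.

Now take $r_1$ as in Corollary \ref{cor-count}, then $t$ near $T$, and then $\delta$ small. The function $f^\delta(\cdot,t)$ has exactly $K'$ zeros in $(0,r_1]$. By (\ref{eq-heights}), $|f^\delta(r_1,t)|$ exceeds every $M_j^\delta(t)$. So $r_1$ lies in the unbounded nodal interval, and all $K$ zeros lie in $(0,r_1]$. Thus $K'=K$.
\end{proof}

\section{Generic Singularities}\label{sec-generic}

Finally we prove Theorem \ref{thm-generic}. Both parts use the following observation, which allows us to apply Lemma \ref{lem-f} to nearby flows.

\begin{lemma}\label{lem-nearby}
Let $u_0^i\to u_0$ in $\cX$, where $u$ is singular at time $T<\infty$. Let $\eta>0$. If $r_1$ is small, then $\delta$ is small, and then $i$ is large, we have $T_i>T-\delta$ and
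\[
|\theta^i-\overline\theta|\le\eta,\qquad a^i\le C\sqrt\delta\qquad\text{for }|x|\le r_1^n,\ |t-T|\le\delta,\ t<T_i .
\]
\end{lemma}

\begin{proof}
At time $T-\delta$ the angle bound holds with $\eta/2$, by Proposition \ref{prop-angle} and Lemma \ref{lem-wp}(c). At $x=\pm r_1^n$ we have $|\theta^i_t|\le Cr_1^{-2}$ by (\ref{eq-deriv}). Now apply the maximum principle to $\theta^i$. The bound on $a^i$ follows from (\ref{eq-holder}).
\end{proof}

\subsection{Stability of Order One}

\begin{proposition}\label{prop-open}
If $u$ has a singularity of order one and $u_0^i\to u_0$ in $\cX$, then $u^i$ has a singularity of order one for large $i$.
\end{proposition}

\begin{proof}
Take $r_1$ and $\delta$ as in Lemma \ref{lem-nearby}, with $2\eta<\omega_0$. By Corollary \ref{cor-count} we may assume that $f(\cdot,T)<0$ on $(0,r_1]$. Since $|f^i_t(r_1,t)|\le\pi$, we may also assume that $f^i(r_1,t)\le\frac12f(r_1,T)<0$ for $|t-T|\le\delta$, $t<T_i$. Consider
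\[
W=c\big(n\delta-r^2-2n(t-t_1)\big).
\]
If $c>0$ is small, then $t_1<T$ is near $T$, and then $i$ is large, we have $f^i<W$ on $[0,r_1]$ at time $t_1$, and on $r=r_1$ for $t_1\le t\le T+\delta$, $t<T_i$. Now $\cP W=0$, and $f^i-W$ is strictly increasing on $[0,3a^i]$. So $f^i<W$ persists. At $r=0$ this gives $T_i\le t_1+\delta/2$.

For large $i$, the function $f^i(\cdot,t_1)$ has exactly one zero in $(0,r_1]$. By Sturm's theorem there is at most one at later times. By Corollary \ref{cor-count}, the order of $u^i$ is one.
\end{proof}

\subsection{Density of Order One}

We use a monotone family of solutions, an idea familiar from generic regularity for free boundaries \cite{FRS}. Let $T(\lambda)$ be the maximal time of the flow from $u_0+\lambda$. By Lemma \ref{lem-wp}, this function is nondecreasing and continuous from the left.

\begin{proposition}\label{prop-dense}
Suppose that the flow from $u_0+\lambda$ has a singularity of order $K\ge2$. Then for $\tilde\lambda<\lambda$ near $\lambda$,
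\[
\lambda-\tilde\lambda\le C\big(T(\lambda)-T(\tilde\lambda)\big)^{9/8}.
\]
\end{proposition}

\begin{proof}
We show that a weighted area between the two curves is nondecreasing.

\emph{Step 1: the weight.} For a small $y_0>0$, let $J(y)=y^2(1-y)\log(y/y_0)$ on $[y_0,1]$, and $J=0$ elsewhere. Let $Z(y)=\int_y^\infty J(\xi)\,d\xi/\xi$. With $D=y\partial_y$, and using $n\ge2$, we have on $(y_0,1)$
\[
y^2\big(\tfrac14Z-\tfrac12J\big)+nJ-DJ\ \ge\ y^2\big(\tfrac14Z+\tfrac12y\log(y/y_0)-1\big).
\]
For $y\le\frac12$ we have $Z\ge\frac1{12}\log\frac1{2y_0}$. So we can fix $y_0$ such that the right side is at least $y^2$. Hence there is $\eta_0>0$ such that
\begin{equation}\label{eq-Z}
y^2\big(\tfrac14Z-\tfrac12J\big)+nJ-D(\hat bJ)\ge0\quad\text{on }(y_0,1),\qquad\text{whenever }|\hat b-1|+|D\hat b|\le\eta_0 .
\end{equation}

\emph{Step 2: monotonicity.} Mark the quantities belonging to $\tilde\lambda$ with a tilde. Take $r_1$ and $\delta$ as in Lemma \ref{lem-nearby} for a small $\eta$, and let $\rho>T-\tilde T$ be small. For $t\in[T-\delta,\tilde T)$ put
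\[
\sigma=\tilde T-t+\rho^{3/2},\qquad \zeta=\sigma^{-1/4}Z(r/\sqrt\sigma).
\]
Let $I(t)$ be the integral of $\zeta$, with respect to area, over the region $\mathcal R_t$ between $\tilde\Gamma_t$ and $\Gamma_t$.

Since $K\ge2$, Theorem \ref{thm-rates} gives $\tilde a\le a\le C(T-t)$. So $a^2/\sigma$ is as small as we wish when $\delta$ and $\rho$ are small. On the support of $\zeta_r$, which is $y_0\sqrt\sigma\le r\le\sqrt\sigma$, both curves therefore consist of two branches with small $p_\pm$ and bounded $Dp_\pm$. There put $\psi_\pm=\pm(\phi_\pm-\tilde\phi_\pm)\ge0$. By Lemma \ref{lem-f},
\[
(f-\tilde f)_r=r(\psi_++\psi_-),\qquad (f-\tilde f)_t=\sum_\pm\big(n\psi_\pm+\hat b_\pm D\psi_\pm\big),
\]
where $\hat b_\pm$ is the mean of $(1+p^2)^{-1}$ between $\tilde p_\pm$ and $p_\pm$. These coefficients satisfy the condition in (\ref{eq-Z}). Since $I=-\int\zeta_r(f-\tilde f)\,dr$, an integration by parts gives
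\[
I'=\int_{\mathcal R_t}\zeta_t+\sum_\pm\int\psi_\pm\big(D(\hat b_\pm D\zeta)-nD\zeta\big)\frac{dr}r .
\]
We have $D\zeta=-\sigma^{-1/4}J$ and $\zeta_t=\sigma^{-5/4}(\frac14Z-\frac12J)$. So the region $r\le y_0\sqrt\sigma$ contributes a nonnegative amount, and by (\ref{eq-Z}) so does the rest. Thus $I'\ge0$.

\emph{Step 3: conclusion.} By Lemma \ref{lem-wp}(b), $I(T-\delta)\ge c(\lambda-\tilde\lambda)$, with $c$ independent of $\tilde\lambda$ and $\rho$. On the other hand $I\le C\sigma^{3/4}$, which tends to $C\rho^{9/8}$ as $t\to\tilde T$. Now let $\rho$ decrease to $T-\tilde T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-generic}]
Openness is Proposition \ref{prop-open}. On the interval where it is finite, the monotone function $T(\lambda)$ has a finite derivative almost everywhere. By Proposition \ref{prop-dense}, its left derivative is infinite wherever the order is at least $2$. So those values of $\lambda$ form a null set. Finally, if $T(0)<\infty$, then $T(\lambda)<\infty$ for all $\lambda\in(-u_0(0),0)$, and density follows.
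\end{proof}

\end{document}
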